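\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\renewcommand{\P}{{\bf P}}
\newcommand{\M}{\vec{\mathcal M}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\codim}{codim}

\title{The Mumford conjecture for Severi varieties\\ of curves with one place at infinity}
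\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Severi variety of plane curves $y^a=x^b+\cdots$ of geometric genus $g$ has the rational cohomology of the moduli space of genus $g$ curves with a tangent vector. The range of degrees tends to infinity with $a$, $b$, and the number of nodes, and does not depend on $g$. We deduce that, for large $a$ and $b$, the variety of nodal curves of this form has trivial rational Picard group in every genus. We also prove the analogous cohomological statement for the Severi strata of irreducible plane curve singularities.
\end{abstract}

\section{Introduction}

Let $a,b\geq 2$ be coprime, and let $A$ be the affine space of polynomials
\[
f=y^a-x^b+\sum_{ai+bj<ab}c_{ij}x^iy^j .
\]
Each curve $C_f\subset \C^2$ is reduced and irreducible and has one place at infinity. Its geometric genus is at most $N=(a-1)(b-1)/2$. Let $V_g\subset A$ be the Severi variety of curves of geometric genus $g$. Let $U_g\subset V_g$ be the locus of nodal curves; these have $N-g$ nodes.

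These are Severi varieties with a maximal tangency condition. For $(a,b)=(d-1,d)$ we get the plane curves of degree $d$ that meet a fixed line only at a fixed smooth point. For $(a,b)=(d,dn-1)$ we get the curves in $|d\tau|$ on the Hirzebruch surface ${\bf F}_n$ that meet a fixed fiber in this way, where $\tau^2=n$. (In both cases one non-zero coefficient has been scaled to $1$.)

Normalization gives a continuous map $V_g\to\M_g$, where $\M_g$ is the moduli space of smooth genus $g$ curves with a point and a non-zero tangent vector there. Our main result says that this map accounts for all the cohomology of low degree.

\begin{maintheorem}\label{thm:A}
For every $k$ there is a constant $K$ with the following property. If $g\geq1$ and $\min(a,b,N-g)\geq K$, then
\[
H^i(\M_g,\Q)\longrightarrow H^i(V_g,\Q)
\]
is an isomorphism for $i\leq k$. In particular, $H^*(V_g,\Q)$ agrees with $\Q[\kappa_1,\kappa_2,\dots]$ in degrees at most $\min(k,(2g-2)/3)$.
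\end{maintheorem}

The last assertion follows from the first by Harer stability and the Madsen--Weiss theorem \cite{Wa,MW}. Some lower bound on $N-g$ is necessary: for $g=N$, the discriminant gives a non-zero class in $H^1(V_g,\Q)$. No such bound is needed in the following consequence, where $W_\bullet$ is the weight filtration.

\begin{maintheorem}\label{thm:B}
For every $k\geq2$ there is a constant $K$ such that the following hold for $\min(a,b)\geq K$ and all $0\leq g\leq N$.
\begin{enumerate}
\item $U_g$ is irreducible and $\Pic_\Q U_g=0$.
\item $W_iH^i(U_g,\Q)=0$ for $0<i\leq\min(k,(2g-2)/3)$. In particular, the classes of all algebraic cycles vanish in these degrees.
\end{enumerate}
\end{maintheorem}

Both theorems are proved in Section~\ref{sec:main}.

The question of whether such spaces carry only tautological classes has mostly been studied for divisors. For Hurwitz spaces it is the Picard rank conjecture. This was proved for degree at most five by Deopurkar and Patel \cite{DP}, in further ranges by Mullane \cite{Mu} and by Landesman and Levy \cite{LL}, and in general in a recent preprint of Wen \cite{We}. For Severi varieties it was raised by Diaz and Harris \cite{DH1} for the plane (see also \cite{Ed}), and in \cite{DP} for Hirzebruch surfaces. The comparison in \cite{DP} carries the result from Hurwitz spaces to Severi varieties when the curves are positive enough for Riemann--Roch to apply.

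In higher degrees, the available methods work at the two ends of the range of genera. If $g$ is small compared with the degree, then Riemann--Roch describes the space of maps in terms of the moduli space of curves; see \cite{Ay,Bi} for results of this kind. At the other end, one studies discriminants by interpolation, as in \cite{To,Au}. Both methods reach only a number of genera that is linear in the degree, out of quadratically many. We know of no earlier result on the higher cohomology of Severi varieties between these extremes. For most $g$, the variety $V_g$ is far from dominating $\M_g$: their dimensions are $g+a+b-1$ and $3g-1$.

We compare $A$ with the corresponding space $A'$ for much larger exponents, where Riemann--Roch does apply. The comparison is proved for all loci of curves with a bounded collection of non-nodal singularities and \emph{any} number of marked nodes, as long as enough nodes remain unmarked. There are three steps.
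\begin{enumerate}
\item In genus zero, label all the nodes. We show that only representations of the symmetric group with a bounded number of boxes below the first row occur in low degree cohomology. This reduces the problem to boundedly many marked nodes, where interpolation applies.
\item In positive genus, express the cohomology in terms of the boundary, where the genus drops. Complicated singularities contribute only in high degrees. A boundary stratum contributes without a shift in degree only if its singularities impose no more conditions than the ones we began with.
\item Induct on the cohomological degree and on the genus. By step (2), the constants do not deteriorate as the genus goes down.
\end{enumerate}
The second assertion in step (2) is a local form of Diaz's bound on complete families of smooth curves \cite{Di}. We prove it by adapting the argument of Grushevsky and Krichever \cite{GK}. The induction on the boundary is modeled on \cite{Ha} and \cite{AC}. The device of forcing a degeneration by collecting branch points comes from \cite{Di,Lo}, and step (1) uses ideas from representation stability \cite{CEF}.

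The proof also applies to the Severi strata of a singularity, studied in \cite{Sh,CMS}. For a plane curve singularity $P$, let $V_g(P)$ be the locus, in a small ball in the base of the miniversal deformation, where the total $\delta$-invariant is $\delta_P-g$.

\begin{maintheorem}\label{thm:C}
For every $k$ there is a constant $K$ with the following property. If $P$ is irreducible of multiplicity at least $K$ and $1\leq g\leq\delta_P-K$, then $H^i(V_g(P),\Q)\cong H^i(\M_g,\Q)$ for $i\leq k$.
\end{maintheorem}

This is proved in Section~\ref{sec:local}.

Our argument needs every curve in the family to be irreducible. It therefore does not settle the conjectures of \cite{DH1} and \cite{DP} for Severi varieties without a tangency condition. We have not made the constants $K$ explicit.

\subsection{Notation}
We work over $\C$, with the analytic topology and rational coefficients. Set $m=a+b-1$, so that $\dim A=N+m$. Giving $x$ and $y$ the weights $a$ and $b$ defines a $\C^*$-action on $A$ with positive weights. All our constructions over $A$ respect this action.
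\begin{description}
\item[$\delta_P$, $\mu_P$:] The $\delta$-invariant and the Milnor number of a singular point $P$. The genus of $C_f$ is $N-\sum\delta_P$.
\item[$|f|$:] The sum of the $\mu_P$ over the non-nodal singular points of $C_f$. It is upper semicontinuous. For a space $Y$ over $A$, we write $Y_{\leq M}$ for the open subset where $|f|\leq M$.
\item[$\Def(P)$:] The base of the miniversal deformation of $P$. We say that $A$ is \emph{versal} at $f$ if $(A,f)\to\prod_P\Def(P)$ is a submersion.
\item[$T$:] The affine space of pairs $\phi=(x(t),y(t))$ of monic polynomials of degrees $a$ and $b$, where $x(t)$ has no $t^{a-1}$ term. The map $T\to V_0$ is finite and bijective.
\end{description}

\section{Preliminaries}

\subsection{Constructible complexes}
Write $\cG\in D^{\geq p}$ if the complex $\cG$ has no cohomology sheaves in degrees below $p$. Say that a constructible complex $\cG$ has \emph{depth at least $d$} if it lies in ${}^pD^{\geq d}$. This means that $i_S^!\cG\in D^{\geq d-\dim S}$ for every stratum $S$ of an adapted Whitney stratification. In that case, for $F$ closed, $H^i_F(\cG)=0$ for $i<d-\dim F$. We use the following standard facts \cite{BBD,Dim}.
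\begin{enumerate}
\item[(P1)] If $j$ is the inclusion of a smooth locally closed subvariety of pure dimension $d$ and $\cL$ is a local system on it, then $Rj_*\cL$ has depth at least $d$.
\item[(P2)] Restriction to the zero locus of $q$ holomorphic functions lowers the depth by at most $q$. In particular, the constant sheaf on a local complete intersection of dimension $d$ has depth at least $d$.
\item[(P3)] Suppose $Y\to A$ is $\C^*$-equivariant and $\cG$ is constructible for an invariant stratification of $Y$. Then $R\Gamma(Y,\cG)$ is unchanged by restricting to the preimage of a weighted ball around the vertex of $A$. If $Y$ is finite over $A$ with one point over the vertex, then $R\Gamma(Y,\cG)$ is the stalk at that point.
\end{enumerate}

\subsection{Dimension estimates}
We recall some facts about a plane curve singularity $P$ from \cite{Te,DH2,GLS}. The $\delta$-constant stratum in $\Def(P)$ has codimension $\delta_P$. Its normalization is smooth and bijective, and is the deformation space of the parametrization. A $\delta$-constant family over a normal base has a simultaneous normalization.

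The equisingular stratum is smooth. Its tangent space is given by an ideal $I^{es}$ contained in the conductor $\fc$. The length $\epsilon_P$ of $\fc/I^{es}$ is zero only for a node. Let $m_i$ be the multiplicities of the essential infinitely near points of $P$. The codimension of the equisingular stratum is $\sum\binom{m_i+1}{2}-\#\{\text{free points}\}-1$. Hence $\epsilon_P\geq\sum(m_i-1)-1$, and
\begin{equation}\label{eq:eps}
\mu_P\leq2\delta_P\leq(\epsilon_P+1)(\epsilon_P+2).
\end{equation}

\begin{lemma}\label{lem:dim}
Let $0\leq h\leq N$.
\begin{enumerate}
\item We have $\dim V_h\leq h+m$.
\item The curves in $V_h$ having a singular point of multiplicity $\rho$ with $r$ branches form a locus of dimension at most $h+m-(2\rho-r-2)$.
\item For every $\nu$ there is an $M$ such that, if $m\geq \nu(\nu+1)$, the locus $|f|>M$ in $V_h$ has dimension at most $h+m-\nu$.
\item If $m$ is large in terms of $|f|$, then $A$ is versal at $f$.
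\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\in V_h$ and let $C$ be the smooth projective model of $C_f$. The map $\dot f\mapsto\dot f\,dx/f_y$ identifies $T_fA\cap\fc$ with $H^0(C,\omega_C((a+b)\infty))$. This space has dimension $h+m$. By Riemann--Roch, every effective divisor $G$ on $C\setminus\infty$ of degree at most $m$ imposes independent conditions on it. It follows that $T_fA$ surjects onto $O_{C_f}/\fc(-G)$.

Partition $V_h$ into finitely many smooth equisingular pieces. Their tangent spaces lie in $T_fA\cap I^{es}$, which proves (1).

For (2), let $p_i\in C$ be the branches at the singular point $P$, with multiplicities $\rho_i$. Along a piece, each branch keeps the form $(x_P,y_P)+O(t^{\rho_i})$. A tangent vector corresponds, up to sign, to the differential $\dot x\,dy-\dot y\,dx$. Modulo the span of $dx$ and $dy$, this vanishes on $G=\sum(2\rho_i-1)p_i$. Since $\rho\leq\min(a,b)$, we have $\deg G=2\rho-r\leq m$, and (2) follows.

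For (3), we may assume by (2) that all multiplicities are at most $\nu+1$. If $M$ is large, then \eqref{eq:eps} gives $\sum\epsilon_P\geq\nu$. Choose a quotient of $\fc/I^{es}$ of length $\nu$. It is killed by a product of $\nu$ maximal ideals, so it is a quotient of $\fc/\fc(-G)$ with $\deg G\leq\nu(\nu+1)$. It therefore imposes $\nu$ conditions on $T_fA\cap\fc$.

For (4), the Tjurina ideal equals $\fc$ at a node and contains $\mathfrak m_P^{\mu_P}\fc$ at any other singular point. So it contains $\fc(-G)$ with $\deg G$ bounded in terms of $|f|$.
\end{proof}

\begin{lemma}\label{lem:lci}
Let $g\geq1$. Then $V_g$ is homeomorphic to a local complete intersection $\cV_g$ of pure dimension $g+m$, which has a morphism to $\M_g$. If $a,b\geq2g$, this morphism is an affine space bundle.
\end{lemma}

\begin{proof}
Let $\cV_g$ parametrize $(C,\infty,v)\in\M_g$ together with functions $x=\zeta^{-a}+\cdots$ and $y=\zeta^{-b}+\cdots$ regular away from $\infty$. Here $\zeta$ is a local coordinate with $d\zeta(v)=1$. As $a$ and $b$ are coprime, taking the equation of the image gives a bijection $\cV_g\to V_g$. By simultaneous normalization, the normalization of $V_g$ maps onto $\cV_g$. So the bijection is proper, hence a homeomorphism.

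For large $n$, the scheme $\cV_g$ is locally cut out by $2n+2-a-b$ equations in the vector bundle over $\M_g$ with fiber $H^0(O_C(n\infty))^{2}$. This bundle has dimension $3g-1+2(n+1-g)$. Thus every component has dimension at least $g+m$, and equality holds by Lemma~\ref{lem:dim}(1). The last statement is Riemann--Roch.
\end{proof}

\subsection{The comparison map}\label{sec:iota}
Choose coprime integers $a',b'$ much larger than $ab$, with $a\mid a'$. We write $A'$, $V_g'$, $T'$, and so on, for the spaces attached to $(a',b')$.

Choose a general element of $T'$ of the form $(t^a+p(t),\,t^b+q(t))$, with $p$ and $q$ divisible by $t^{ab}$. Its image passes through the origin only at $t=0$ and is nodal elsewhere. Write every power of $t$ in $p$ and $q$ as a monomial in $x=t^a$ and $y=t^b$, using a power of $x$ for $t^{a'}$. We obtain a polynomial map
\[
\Phi=(x+p,\,y+q)\colon\C^2\to\C^2,
\]
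tangent to the identity at the origin.

For $f\in A$, the curve $\Phi(C_f)$ has an equation $\iota(f)\in A'$. Restrict $\iota$ to a small ball around the vertex. Then $\Phi$ carries the singularities of $C_f$ isomorphically to singularities of $C_{\iota(f)}$, and $C_{\iota(f)}$ has in addition $N'-N$ distant nodes. The map $\iota$ preserves $(C,\infty,v)$, and in genus zero it preserves the coordinate $t$.

Suppose that a space $Y$ with a complex $\cG$ is defined over $A$, and $(Y',\cG')$ is defined in the same way over $A'$. In the cases we consider, $\iota$ lifts to these spaces by leaving the distant nodes unmarked and unsmoothed. Using (P3), we get a map
\[
\iota^*\colon R\Gamma(Y',\cG')\to R\Gamma(Y,\cG).
\]

\begin{definition}
The pair $(Y,\cG)$ is \emph{$k$-stable} if the cone of $\iota^*$ lies in $D^{\geq k}$. That is, $\iota^*$ is bijective in degrees below $k$ and injective in degree $k$.
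\end{definition}

Every local system is $(-1)$-stable.

\subsection{Singularity types}

\begin{definition}
A \emph{type} $\sigma$ is a set of isomorphism classes of $s$-tuples of non-nodal plane curve singularities, for some $s\geq0$, satisfying two conditions. All the tuples have the same topological type. In every algebraic versal family, the locus where they occur is smooth, locally closed, and of a fixed codimension. We write this codimension as $\delta(\sigma)+c(\sigma)$, where $\delta(\sigma)$ is the total $\delta$-invariant.

A \emph{coefficient system} on $\sigma$ assigns a local system of finite rank to the base of every family of $s$-tuples of germs of type $\sigma$. The assignment must be functorial for pullbacks and isomorphisms of families.
\end{definition}

We have $\sum\epsilon_P\leq c(\sigma)\leq\sum\mu_P$. By \eqref{eq:eps}, bounding $c(\sigma)$ is therefore equivalent to bounding $\sum\mu_P$.

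Let $X(h,\sigma,n)$ be the space of tuples $(f,P_1,\dots,P_s,Q_1,\dots,Q_n)$ as follows. The curve $f$ lies in $V_h$. The $P_i$ are all its non-nodal singular points, and they form a tuple of type $\sigma$. The $Q_j$ are distinct nodes. We always assume that $\min(a,b)$ is large in terms of $c(\sigma)$. Then by versality, $X(h,\sigma,n)$ is smooth, possibly empty, of pure dimension
\begin{equation}\label{eq:dimX}
h+m-c(\sigma).
\end{equation}

We will meet several pairs $(Y,\cG)$, where $Y$ is quasi-finite over $A$ and parametrizes curves with some data at their singular points. We call such a pair \emph{local} if it has the following two properties.
\begin{enumerate}
\item Its definition refers only to the deformations of the singular points, makes sense over any versal family, and commutes with smooth base change. Thus, where $A$ is versal, the germ of $(Y,\cG)$ is pulled back from a model over $\prod\Def(P)$.
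\item If $P$ is a node, then either the model lies over the origin of the disc $\Def(P)$, or $P$ enters the model only through the stratification of this disc by its origin.
\end{enumerate}
Call a node \emph{special} if it is marked or is of the second kind in (2).

\begin{lemma}\label{lem:strat}
Let $(Y,\cG)$ be local, and let $\min(a,b)$ be large in terms of $M$. Then $Y_{\leq M}$ has a finite stratification such that for every stratum $S$ and every $j$,
\[
H^*(S,\cH^j(i_S^!\cG))=H^*(X(h_S,\sigma_S,n_S),\cL_{S,j})^{\Gamma_S}.
\]
Here $h_S$ is the genus along $S$, and $n_S$ is the number of special nodes. The type $\sigma_S$ has $c(\sigma_S)\leq M$, the coefficient system $\cL_{S,j}$ is defined on $\sigma_S$, and $\Gamma_S$ is a finite group. If $\iota$ lifts to a map from $Y$ to $Y'$, then these data are the same for both, and the identifications commute with $\iota^*$.
\end{lemma}

\begin{proof}
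By Lemma~\ref{lem:dim}(4), $A$ is versal at all the curves in question. Partition $Y_{\leq M}$ by the genus, the topological types of the singular points, and the combinatorics of the data they carry. On each piece, order the non-nodal points and the special nodes. This gives a Galois cover, with group $\Gamma_S$.

The functor $i^!$ commutes with smooth base change. So the following loci depend only on the analytic types of the non-nodal points: where a piece is singular, where its data fail to form a finite covering, and where the sheaves $\cH^j(i^!\cG)$ fail to be locally constant. Remove these loci, invariantly under $\Gamma_S$, and continue by Noetherian induction. The ordered version of each resulting stratum is a finite covering of a space $X(h_S,\sigma_S,n_S)$. Let $\cL_{S,j}$ be the direct image of $\cH^j(i_S^!\cG)$.

By property (2), this sheaf does not depend on the families of nodes, since an automorphism of a disc fixing the origin is isotopic to the identity. For an arbitrary family of type $\sigma_S$, we define it by locally inducing the family from a versal one. Any two choices are dominated by a third through smooth maps, so the result is canonically independent of the choice. Thus $\cL_{S,j}$ is a coefficient system.

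Finally, the germs at $z$ and $\iota(z)$ are smooth over the same model, because each distant node contributes a point. The map $\iota$ commutes with the maps to this model. This gives the last statement.
\end{proof}

\section{Genus zero}\label{sec:zero}
In this section we prove stability for rational curves with any number of marked nodes, provided that enough nodes are left unmarked.

\subsection{Interpolation}
Fix $n$ and a type $\sigma$ whose singularities have $r_1,\dots,r_s$ branches. A \emph{marking} is a tuple of disjoint reduced divisors on the $t$-line, of degrees $r_1,\dots,r_s,2,\dots,2$, with $n$ twos. Let $Y(\sigma,n)$ be the space of $\phi\in T$ with a marking such that $\phi$ sends each divisor to a point, and the images of the germs of $\phi$ along the divisors form a tuple of type $\sigma$ followed by $n$ nodes. There is no condition elsewhere. In particular, further branches may pass through the marked points.

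By finite determinacy, these conditions depend only on jets of $\phi$ of a length $l$ bounded in terms of $c(\sigma)$. Let $J(\sigma,n)$ be the space of markings together with jets satisfying the conditions. Let $R$ be an integer greater than $l$ times the total degree of a marking.

\begin{lemma}\label{lem:interp}
Let $\min(a,b)$ be large in terms of $c(\sigma)$ and $n$.
\begin{enumerate}
\item The map $Y(\sigma,n)\to J(\sigma,n)$ is an affine space bundle. The space $Y(\sigma,n)$ is a topological manifold, and contains $X(0,\sigma,n)$ as a dense Zariski open subset.
\item Let $z$ consist of $\phi_0\in T$ and a tuple of divisors of the above degrees, not necessarily reduced or disjoint. Suppose that $\phi_0$ sends the support of each divisor to a point, and that $d\phi_0$ vanishes to order at least $R$ at every point of the supports. Then $z$ has arbitrarily small neighborhoods $\Omega$ for which
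\[
Y(\sigma,n)\cap\Omega\to J_\Omega(\sigma,n)
\]
is a homotopy equivalence. Here $J_\Omega\subset J$ is the locus where the marking lies in given small discs around the supports, with the same degrees in each disc as $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is Hermite interpolation. Interpolation also shows that $Y(\sigma,n)$ is locally the product of a smooth space with the locus of the prescribed type in the deformation space of the parametrized germs. This locus is homeomorphic to its smooth image in $\prod\Def(P)$. The complement of $X(0,\sigma,n)$ is defined by conditions on jets at the marking and at up to three more points. These jets are independent, and in each case there are more conditions than new points. So the complement has positive codimension.

For (2), let $\Pi$ be the monic polynomial whose divisor is $l$ times the marking. Write $\Pi=\prod\Pi_i$, where $\Pi_i$ has its roots near the $i$th point $t_i$ of the support. Division by $\Pi$ gives coordinates near $z$: the marking, the remainders of $\phi-\phi_0(t_i)$ modulo $\Pi_i$, and the free coefficients of the quotient. By hypothesis, all the remainders vanish at $z$.

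The conditions defining $Y(\sigma,n)$ do not involve the quotient. They are invariant under simultaneous scaling of the remainders, since this dilates the germs about the points $\phi_0(t_i)$. Take $\Omega$ to be a product in these coordinates, with a ball for the remainders and a ball for the quotient. Dropping the bound on the remainders and forgetting the quotient is then a homotopy equivalence onto $J_\Omega(\sigma,n)$.
\end{proof}

\begin{proposition}\label{prop:few}
Fix $k$, $c$, and $n$. If $\min(a,b)$ is large, then $(X(0,\sigma,n),\cL)$ is $k$-stable for all $\sigma$ with $c(\sigma)\leq c$ and all coefficient systems $\cL$.
\end{proposition}

\begin{proof}
We induct on $k$, starting with $k=-1$. The system $\cL$ is defined on $Y=Y(\sigma,n)$. The maps $Y\to J$ and $Y'\to J$ are homotopy equivalences. They commute with $\iota$ up to the homotopy given by the straight path from $\Phi$ to the identity. So $\iota^*$ is an isomorphism for $(Y,\cL)$.

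Since $Y$ is a manifold, Lemma~\ref{lem:dim}(3) gives an $M=M(k,c)$ such that passing to $Y_{\leq M}$ and $Y'_{\leq M}$ does not change the cohomology in degrees up to $k+1$. Apply Lemma~\ref{lem:strat}, keeping $X(0,\sigma,n)$ as the open stratum. For every other stratum $S$, we have $n_S\leq n$ and $i_S^!\cL=\cL[-2\codim S]$. By induction, $(S,i_S^!\cL)$ is $(k+1)$-stable. The localization triangle now shows that the open stratum is $k$-stable.
\end{proof}

\subsection{Permuting the nodes}
A rational curve of type $\sigma$ has $n_\sigma=N-\delta(\sigma)$ nodes. The symmetric group $\mathfrak S_{n_\sigma}$ acts freely on $X(0,\sigma,n_\sigma)$.

\begin{proposition}\label{prop:level}
For all $k$ and $c$ there is an $r$ such that the following holds when $\min(a,b)$ is large. Let $c(\sigma)\leq c$, let $\cL$ be a coefficient system, and let $i<k$. Then no non-zero class in $H^i(X(0,\sigma,n_\sigma),\cL)$ is anti-invariant under each of $r$ disjoint transpositions.
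\end{proposition}

\begin{proof}
We induct on $k$; the case $k=0$ is vacuous. Set $X=X(0,\sigma,n_\sigma)$. Record each singular point by its preimage divisor on the $t$-line. Let $\ol X$ be the closure of $X$ in the product of $T$ with the corresponding symmetric powers of the line. It is finite over $T$. Let $\cK$ be the derived direct image of $\cL$ on $\ol X$.

Let the transpositions be $\tau_1=(1\,2),\tau_2,\dots,\tau_r$. Choose $R$ as in Lemma~\ref{lem:interp}, large enough for $\sigma$ together with either two nodes or a tacnode. Let $\Pi$ be the monic polynomial with divisor $P_1+\dots+P_s+Q_1$. Define $Z\subset\ol X$ by
\[
Q_1=Q_2,\qquad \Pi^R\mid dx/dt,\qquad \Pi^R\mid dy/dt.
\]
These are $q$ homogeneous equations, where $q$ is bounded in terms of $c$. The set $Z$ contains the vertex, is preserved by all the $\tau_i$, and is fixed pointwise by $\tau_1$. By (P3), we have $R\Gamma(X,\cL)=R\Gamma(Z,\cK|_Z)$.

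\medskip\noindent\textbf{Claim.} \emph{The transposition $\tau_1$ acts trivially on $\cH^0(\cK)_z$ for every $z\in Z$.}
\medskip

Let $z_0$ be obtained from $z$ by forgetting all the $Q_j$. Let $W$ be a local branch of $X(0,\sigma,0)$ at $z_0$. For a curve in $W$, let $I$ be the set of its nodes whose preimage divisor is close to the divisor $Q_1=Q_2$ of $z$. Near $z$, the space $X$ is a covering of the union of the branches $W$, given by labelings of the nodes in which the labels $1$ and $2$ lie in $I$. So it suffices to realize each transposition of $I$ by a loop in $W$ that fixes the other nodes and acts trivially on $\cL$.

The covering of $W$ by ordered pairs in $I$ is part of the germ of $X(0,\sigma,2)$ at $(z_0,Q_1,Q_2)$. By Lemma~\ref{lem:interp}, the local branches of the two germs correspond to the components of $J_\Omega(\sigma,2)$ and $J_\Omega(\sigma,0)$. The forgetful map between these is a fibration with connected fibers: one chooses distinct points in punctured discs, and then the jets of two nodes. Hence the monodromy of $W$ is doubly transitive on $I$.

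Now apply the lemma to $\sigma$ together with a tacnode placed at $Q_1$. Its jet space also surjects onto $J_\Omega(\sigma,0)$. So the closure of $W$ contains curves, arbitrarily close to $z_0$, whose non-nodal singularities are a tuple of type $\sigma$ and one tacnode near $Q_1$. By versality, there is a loop in $W$ which deforms this tacnode as $y^2=(x^2-\varepsilon)^2$, with $\varepsilon$ going once around zero. It exchanges two elements of $I$ and fixes all other nodes. It acts trivially on $\cL$, because $\cL$ extends over $Y(\sigma,0)$. Its conjugates give all the transpositions of $I$. This proves the claim.

\medskip
Let $\cK^-$ be the $\tau_1$-anti-invariant summand of $\cK|_Z$. By the claim, $\cK^-\in D^{\geq1}$. By (P1) and (P2), it has depth at least $m-c-q$. So Lemma~\ref{lem:dim}(3) gives an $M=M(k,c)$ such that passing to $Z_{\leq M}$ does not change its cohomology in degrees below $k$.

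The pair $(Z,\cK^-)$ is local, since the equations of $Z$ are intrinsic conditions on divisors on the normalization. Stratify $Z_{\leq M}$ as in Lemma~\ref{lem:strat}, invariantly under the $\tau_i$. As $\cK^-\in D^{\geq1}$, the cohomology in degrees below $k$ is built from the groups
\[
H^p(X(0,\sigma_S,n_{\sigma_S}),\cL_{S,j})^{\Gamma_S},\qquad j\geq1,\quad p<k-1.
\]
Along $S$, at most $\delta(\sigma_S)\leq M$ labels lie at non-nodal points. So at least $r-1-M$ of the transpositions preserve $S$ and act on it by exchanging marked nodes. For large $r$, the inductive hypothesis says that these groups have no class anti-invariant under all of those transpositions. The same then holds for the sum over the orbit of $S$, with all the $\tau_i$. Taking isotypic parts is exact, so the proposition follows.
\end{proof}

\begin{proposition}\label{prop:zero}
For all $k$ and $c$ there is a $K$ such that $(X(0,\sigma,n),\cL)$ is $k$-stable whenever $c(\sigma)\leq c$ and $\min(a,b,N-n)\geq K$.
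\end{proposition}

\begin{proof}
Fix $i\leq k$, and set $E=H^i(X(0,\sigma,n_\sigma),\cL)$. Take $r$ from Proposition~\ref{prop:level}, applied with $k+1$. We may assume that $n_\sigma\geq 2r$ and $n_\sigma-n\geq r$.

By Young's rule, the irreducible representation attached to a partition $\lambda$ has a vector anti-invariant under $r$ disjoint transpositions if $\lambda_1\leq n_\sigma-r$. So every constituent of $E$ has $\lambda_1>n_\sigma-r$. Therefore $E$ is a summand of a sum of copies of the space $E_r$ of functions on the set of injections $[r]\to[n_\sigma]$.

For $I\subset[n]$, let $E(I)$ be the invariants of the pointwise stabilizer of $I$. It is the cohomology of the space with nodes marked by $I$. We claim that
\begin{equation}\label{eq:colim}
E([n])=\mathop{\rm colim}_{I\subset[n],\ |I|\leq r}E(I).
\end{equation}
It suffices to check this for $E_r$. The orbits of the stabilizer of $I$ correspond to the partial injections from $[r]$ to $I$; all of these occur, since $n_\sigma-n\geq r$. For a partial injection $\pi$, let $1_\pi$ be the indicator function of its extensions. By triangularity, the $1_\pi$ with image in $I$ form a basis of $E_r(I)$. These bases are compatible with inclusions, and each $\pi$ has an image of size at most $r$. This proves \eqref{eq:colim}.

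The same formula holds over $A'$, and $\iota^*$ commutes with forgetting marked nodes. By Proposition~\ref{prop:few}, $\iota^*$ is an isomorphism on every term of the colimit. So it is an isomorphism on $H^i(X(0,\sigma,n),\cL)$.
\end{proof}

\section{The boundary}\label{sec:boundary}
Let $h\geq1$, and set $X=X(h,\sigma,n)$, where $c(\sigma)\leq c$. Attach to each point of $X$ the cycle $D=\sum\delta_P\cdot P$. In this section and the next, $\ol X$ denotes the closure of $X$ in
\[
A\times\Sym^{N-h}(\C^2)\times(\C^2)^{s+n}.
\]
It is finite over $A$. By semicontinuity of $\delta$, at every point $z\in\ol X$ we have
\[
D=\sum_P(\delta_P-e_P)\cdot P\qquad\text{with } e_P\geq0.
\]
The curve at $z$ has genus $h-e(z)$, where $e(z)=\sum e_P$. Let $\partial\subset\ol X$ be the closed subset where $e(z)>0$.

Fix a coefficient system $\cL$ and let $\cK$ be its derived direct image on $\ol X$. Let $\cK_!$ be the extension by zero of the restriction of $\cK$ to $\ol X\setminus\partial$. We have a triangle
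\begin{equation}\label{eq:triangle}
\cK_!\to\cK\to\cK|_\partial.
\end{equation}

\subsection{Strata of large codimension}
We do not know that $\partial$ is locally defined by one equation, so (P2) does not apply to it directly. The following weaker statement is enough.

\begin{lemma}\label{lem:force}
Let $z\in\partial$. Let $P$ be a singular point with $e_P>0$, of multiplicity $\rho$ and with $r$ branches. Then there are $q=\min(\rho,\,2e_P+\rho-r)$ holomorphic functions near $z$, vanishing at $z$, whose common zero locus lies in $\partial$.
\end{lemma}

\begin{proof}
Choose a general linear function $\ell$ vanishing at $P$. In a polydisc around $P$, it presents the nearby curves as degree $\rho$ covers of a disc. The Weierstrass polynomial of the discriminant has degree $2\delta_P+\rho-r$. Divide it by $\prod(\ell-\ell(Q))^2$, where $Q$ runs over the part of $D$ in the polydisc. The quotient $B(\ell)$ is monic of degree $2e_P+\rho-r$. Its lower coefficients are holomorphic and vanish at $z$. Away from $\partial$, it is the branch polynomial of the normalized cover.

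Take the $q$ lowest coefficients of $B$, and suppose that they all vanish at a point outside $\partial$. If $q=\rho$, then a smooth cover of degree $\rho$ has total ramification at least $\rho$ in one fiber, which is impossible. Otherwise, the cover is branched over only one point. It is then a union of $r$ discs, with total ramification $\rho-r$. This contradicts $e_P>0$.
\end{proof}

\begin{proposition}\label{prop:depth}
For every $p\geq0$ there is a $\nu_p$, depending only on $p$ and $c$, such that $H^i_F(\ol X,\cK_!)=0$ for all $i<p$ and all closed subvarieties $F\subset\ol X$ of codimension at least $\nu_p$.
\end{proposition}

\begin{proof}
Choose a Whitney stratification adapted to $\cK_!$, $\partial$, and $F$, along whose strata the curves are equisingular. We show by induction on $p$ that $i_S^!\cK_!\in D^{\geq p}$ whenever $\codim S\geq\nu_p$. We may take $\nu_0=0$.

Suppose $\nu_p$ is given, and let $S$ have large codimension $\nu$. If $S$ is not in $\partial$, then $i_S^!\cK_!\in D^{\geq\nu}$ by (P1). So let $z\in S\subset\partial$, and choose $P$ and $q$ as in Lemma~\ref{lem:force}. By \eqref{eq:dimX} and Lemma~\ref{lem:dim}(2),
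\[
\nu+c+2\ \geq\ e_P+2\rho-r\ \geq\ \rho+\tfrac12(2e_P+\rho-r)\ \geq\ \tfrac32\,q.
\]
Hence $\nu-q\geq\nu_p+p$ once $\nu$ is large in terms of $p$ and $c$.

Let $\Sigma$ be a small normal slice to $S$ at $z$, and let $Z\subset\Sigma$ be the zero locus of the $q$ functions. The complex $\cK_!$ vanishes on $Z$. Therefore
\[
\cH^{i+1}(i_S^!\cK_!)_z=H^i(\Sigma\setminus z,\cK_!)=H^i(\Sigma\setminus z,\,Z\setminus z;\,\cK_!).
\]
On $\Sigma\setminus z$, the complex $\cK_!$ is an iterated extension of complexes $\cG=Rj_*\mathcal N[-t]$. Here $t\geq0$, the map $j$ is the inclusion in $\Sigma$ of $S_1\cap\Sigma$ for a stratum $S_1\neq S$, and $\mathcal N$ is a local system. It suffices to show that $H^i(\Sigma\setminus z,Z\setminus z;\cG)=0$ for $i<p$.

If $\codim S_1\geq\nu_p$, then $t\geq p$ by induction, and we are done. Otherwise $\dim(S_1\cap\Sigma)>\nu-\nu_p\geq q+p$. Since $R\Gamma(\Sigma\setminus z,\cG)=\cG_z=R\Gamma(Z,\cG)$, the relative group equals $H^i_{\{z\}}(\cG|_Z)$. By (P1) and (P2), $\cG|_Z$ has depth at least $p$. So this group vanishes for $i<p$.
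\end{proof}

\subsection{A local form of Diaz's theorem}

\begin{proposition}\label{prop:diaz}
Let $W\subset\ol X$ be an analytic germ at $z\in\partial$ with $W\cap\partial=\{z\}$. Then $\dim W\leq e(z)$.
\end{proposition}

\begin{proof}
Suppose that $\dim W>e(z)\geq1$. Replace $W$ by the normalization of a component of maximal dimension. Embed it in an affine space with $z$ at the origin, and set $W^*=W\setminus z$.

Choose $P$ with $e_P>0$, and take $\ell$ and a polydisc as in Lemma~\ref{lem:force}. Over $W^*$, the parts of the curves in the polydisc have a simultaneous normalization. This is a family of branched covers of a disc, whose branch points tend to $0$ as $w\to z$. Its ends correspond to the branches of $P$, of multiplicities $\rho_i$ say. Complete it to a family of compact curves by gluing in one disc at each end, with center $\infty_i$ and coordinate $\zeta_i=\ell^{-1/\rho_i}$. These coordinates describe disjoint embedded discs $|\zeta_i|\leq R(w)$, where $R(w)\to\infty$ as $w\to z$.

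Suppose that the connected components of the compact curve have genera $\gamma_j$ and contain $r_j$ of the points $\infty_i$. Riemann--Hurwitz gives $\sum(\gamma_j+r_j-1)=e_P$. So there is a family of components $\Gamma_w$ that either has genus zero and contains two of the $\infty_i$, or has genus $\gamma$ with $1\leq\gamma\leq e(z)$.

\medskip\noindent\textbf{Case: genus zero.}
Let $t$ be the coordinate on $\Gamma_w$ with $t=\zeta_1^{-1}+O(1)$ at $\infty_1$ and $t(\infty_2)=0$. Then $\lambda=(dt/d\zeta_2)(\infty_2)$ is a nowhere vanishing holomorphic function on $W^*$. By Koebe's theorem, the complement of the first disc has diameter at most $4/R$ in the $t$-plane. It contains the second disc, so Cauchy's estimate gives $|\lambda|\leq4/R^2$. Thus $\lambda\to0$ at $z$. But $1/\lambda$ extends across $z$, since $W$ is normal of dimension at least two. This is a contradiction.

\medskip\noindent\textbf{Case: genus $\gamma\geq1$.}
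Choose one of the points $\infty_i$ on $\Gamma_w$, and drop the index. For $\xi\in\Gamma_w\setminus\infty$, let $u$ be the harmonic function on $\Gamma_w\setminus\{\xi,\infty\}$ that has a singularity $\log|t|$ at $\xi$, in a local coordinate $t$, and satisfies $u=-\log|\zeta|+o(1)$ at $\infty$. The differential $\eta=2\partial u$ has two simple poles, imaginary periods, and $2\gamma$ zeros. Let $\Theta(w,\xi)$ be the sum of the values of $u$ at these zeros. This function is continuous. We establish three properties of it.

\smallskip
(a) \emph{We have $\Theta\to+\infty$ as $\xi\to\infty$, locally uniformly on $W^*$.}

Put $\theta=\zeta(\xi)$ and $v=u+\log|\theta|$. On a fixed disc we have $v=\log|\zeta-\theta|-\log|\zeta|+\psi$, where $\psi$ is harmonic and $\psi(0)=0$. Both $\psi$ and the restriction of $v$ to the outside of the disc depend smoothly on $\xi$ up to $\xi=\infty$, where they vanish. So they are $O(|\theta|)$. Hence
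\[
\eta=\frac{\theta\,d\zeta}{\zeta(\zeta-\theta)}+2\partial\psi
\]
has no zeros in a smaller fixed disc. It follows that $\Theta=-2\gamma\log|\theta|+O(1)$.

\smallskip
(b) \emph{We have $\inf_\xi\Theta(w,\xi)\to-\infty$ as $w\to z$.}

Take $\xi$ outside the disc $|\zeta|\leq R$. On this disc, write $u=-\log|\zeta|+\psi$, so that $\psi(0)=0$. Let $\psi_{\max}$ be the maximum of $\psi$ there. Harnack's inequality gives $\psi\leq\psi_{\max}/2$ on $|\zeta|=R/3$. Since $u$ is subharmonic away from $\infty$, its maximum on $|\zeta|=R$ is at most its maximum on $|\zeta|=R/3$. Therefore $\psi_{\max}\leq2\log3$.

It follows that $|\partial\psi/\partial\zeta|=O(1/R)$ on $|\zeta|\leq R/2$. So $\eta$ has no zeros in $|\zeta|\leq\varepsilon R$, for an absolute constant $\varepsilon>0$. Outside that disc, $u\leq-\log R+O(1)$ by the maximum principle. Thus $\Theta\leq-2\gamma\log R+O(1)$.

\smallskip
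(c) \emph{Through every point $(w_0,\xi_0)$ there is a complex analytic curve on which $\Theta$ is constant and $w$ is not.}

Locally, choose a symplectic homology basis, with normalized differentials $\omega_j$ and period matrix $\tau(w)$. Let $\mathrm{AJ}(w,\xi)\in\C^\gamma$ be a local lift of the Abel--Jacobi image of $\xi-\infty$. Write $\mathrm{AJ}(w_0,\xi_0)=\alpha+\tau(w_0)\beta$ with $\alpha$ and $\beta$ real. Let $\Lambda$ be the locus defined by the $\gamma$ holomorphic equations
\[
\mathrm{AJ}(w,\xi)=\alpha+\tau(w)\beta.
\]
Let $\eta_0$ be the normalized differential of the third kind with the same residues as $\eta$. By the reciprocity law, $\eta_0-2\pi i\sum\beta_j\omega_j$ has imaginary periods along $\Lambda$, so it equals $\eta$ there. Thus $\eta$ varies holomorphically along $\Lambda$.

The multivalued function $\exp\int\eta$, normalized to be $\zeta^{-1}(1+o(1))$ at $\infty$, has absolute value $e^u$. The product of its local branches over the zeros of $\eta$ is therefore a holomorphic function on $\Lambda$ with absolute value $e^\Theta$. Its level set through $(w_0,\xi_0)$ has dimension at least $(\dim W+1)-\gamma-1\geq1$. This level set meets each $\Gamma_w$ at most once, because the Abel--Jacobi map is injective. This proves (c).

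\smallskip
Fix a small sphere around $z$ in $W$. By (a), $\Theta$ is bounded below over this sphere. By (b), some non-empty sublevel set of $\Theta$ lies over the interior of the ball and has no points over the sphere. By (a), the function $\|w\|^2$ attains a maximum on this sublevel set. This contradicts (c) and the maximum principle.
\end{proof}

\section{Arbitrary genus}\label{sec:main}

\begin{proposition}\label{prop:main}
For all $k$ and $c$ there is a $K$ such that $(X(h,\sigma,n),\cL)$ is $k$-stable for every coefficient system $\cL$ whenever
\[
c(\sigma)\leq c\qquad\text{and}\qquad\min(a,\,b,\,N-h-n)\geq K.
\]
\end{proposition}

\begin{proof}
We induct on $k$, starting with $k=-1$. Given $k$ and $c$, take $M$ from Lemma~\ref{lem:dim}(3) with $\nu=\nu_{k+4}+c$. Choose $K$ large enough for that lemma, for Lemma~\ref{lem:strat} with this $M$, for Proposition~\ref{prop:zero} with $(k,c)$, and for the inductive hypothesis with $(k-1,M)$. Keeping $K$ fixed, we induct on $h$. The case $h=0$ is Proposition~\ref{prop:zero}.

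Let $h\geq1$, and use the notation of Section~\ref{sec:boundary}. The vertex lies in $\partial$, so (P3) gives
\[
R\Gamma(X,\cL)=R\Gamma(\ol X,\cK)=R\Gamma(\partial,\cK|_\partial).
\]
The set $F=\partial\setminus\partial_{\leq M}$ has codimension at least $\nu_{k+4}$ in $\ol X$. It is disjoint from $X$, so $R\Gamma_F(\cK)=0$. By \eqref{eq:triangle} and Proposition~\ref{prop:depth}, we get
\[
H^i_F(\cK|_\partial)=H^{i+1}_F(\cK_!)=0\qquad\text{for } i\leq k+2.
\]
The same holds over $A'$. It therefore suffices to show that $(\partial_{\leq M},\cK|_\partial)$ is $k$-stable.

This pair is local. Its special nodes are the marked nodes and the nodes with $e_P=1$. Apply Lemma~\ref{lem:strat}. Every stratum $S$ has $h_S<h$ and $n_S\leq n+h-h_S$. Hence
\[
N-h_S-n_S\geq N-h-n\geq K.
\]
We must show that $(X(h_S,\sigma_S,n_S),\cL_{S,j})$ is $(k-j)$-stable for all $j\geq0$. For $j\geq1$, this follows from the induction on $k$. For $j=0$, it follows from the induction on $h$ once we show that
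\begin{equation}\label{eq:nogrowth}
\cL_{S,0}\neq0\quad\Longrightarrow\quad c(\sigma_S)\leq c(\sigma).
\end{equation}

The proof of \eqref{eq:nogrowth} is the same over $A$ and over $A'$. Suppose that $\cH^0(i_S^!(\cK|_\partial))$ is non-zero at $z\in S$. Then there is a non-zero section of $\cL$, on the part of $X$ near $z$, whose germ vanishes at every point of $\partial\setminus S$. Let $W$ be a local analytic branch of $\ol X$ on which this section is non-zero. Since $W\cap X$ is connected, the germ of the section is non-zero at every point of $W$. Thus $W\cap\partial\subset S$.

Cut $W$ by $\dim S$ functions that restrict to coordinates on $S$ centered at $z$. The result meets $\partial$ only at $z$. By Proposition~\ref{prop:diaz} and \eqref{eq:dimX},
\[
h-h_S\ \geq\ \dim X-\dim S\ =\ h-h_S+c(\sigma_S)-c(\sigma).
\]
This proves \eqref{eq:nogrowth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
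By Lemma~\ref{lem:lci} and (P2), the constant sheaf on $V_g$ has depth at least $g+m$. So Lemma~\ref{lem:dim}(3) gives an $M=M(k)$ such that $V_g$ and $(V_g)_{\leq M}$ have the same cohomology in degrees up to $k+1$. The same holds for $V_g'$.

The pair $(V_g,\Q)$ is local and has no special nodes. By Lemma~\ref{lem:strat} and Proposition~\ref{prop:main}, it is $(k+1)$-stable when $\min(a,b,N-g)$ is large. Thus $H^i(V'_g)\to H^i(V_g)$ is an isomorphism for $i\leq k$. This map commutes with pullback from $\M_g$. Finally, $a',b'\geq2g$, so $V_g'\to\M_g$ is a homotopy equivalence by Lemma~\ref{lem:lci}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The variety $U_g$ is smooth. If it is irreducible and $W_1H^1=W_2H^2=0$, then $\Pic_\Q U_g=0$. Indeed, a smooth compactification then has no $H^1$, and its $H^2$ is spanned by the boundary divisors. So it suffices to compute the groups $W_iH^i(U_g)$.

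Let $K_1$ be the constant of Theorem~\ref{thm:A}. If $g=0$, then $U_g$ is open in the affine space $T$. If $N-g<K_1$ and $\min(a,b)$ is large, then $U_g$ is a finite quotient of an open subset of an affine space bundle over the ordered configuration space of $N-g$ points of $\C^2$. In both cases $U_g$ is irreducible and $W_iH^i(U_g)=0$ for all $i>0$.

In the remaining cases, let $\widetilde V$ be the normalization of the space $(V_g)_{\leq M}$ of the previous proof. It is smooth, homeomorphic to $(V_g)_{\leq M}$, and contains $U_g$ as a dense open subset. The morphism $\widetilde V\to\M_g$ induces an isomorphism of mixed Hodge structures in degrees up to $k$. Hence $U_g$ is irreducible, and
\[
W_iH^i(\M_g)\to W_iH^i(U_g)
\]
is surjective for $i\leq k$.

The source is spanned by monomials in the $\kappa$ classes for $i\leq(2g-2)/3$, by \cite{Wa,MW}. This also holds for $i\leq2$ and all $g\geq1$. Indeed, $H^1(\ol{\mathcal M}_{g,1})=0$, and $H^2(\ol{\mathcal M}_{g,1})$ is spanned by $\kappa_1$, $\psi$, and boundary classes \cite{AC}.

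It remains to see that the $\kappa$ classes vanish on $U_g$. The normalized curves are immersed, so the two sections $dx$ and $dy$ generate the line bundle $\omega((\max(a,b)+1)\infty)$ on the universal curve. Its first Chern class therefore has square zero. The tangent vector $v$ trivializes the normal bundle of the section $\infty$. It follows that $c_1(\omega)^2=0$, and hence $\kappa_j=0$ for all $j\geq1$.
\end{proof}

\section{From Severi varieties to Severi strata}\label{sec:local}
We used the $\C^*$-action on $A$ only to reduce to a neighborhood of the vertex. We can therefore replace the vertex by any irreducible singularity.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\rho$ be the multiplicity of $P$. Truncate a parametrization of $P$ and add general terms of high order. For large coprime $a'$ and $b'$, this gives a $\phi_0\in T'$ whose image $f_0\in A'$ has the singularity $P$ at $t=0$ and only nodes elsewhere. By Lemma~\ref{lem:dim}(4), we may assume that $A'$ is versal at $f_0$. Let $B\subset A'$ be the smooth germ at $f_0$ along which these nodes persist. It is the product of $\Def(P)$ with a smooth germ. So $V_g(P)$ has the cohomology of $B\cap V_g'$ in a small ball.

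Repeat the proof of Theorem~\ref{thm:A} with $B$ in place of $A$ and with the inclusion in place of $\iota$. Over $B$, count only the singular points near $P$. Replace $N$, $m$, and $\min(a,b)$ by $\delta_P$, $a'+b'-1$, and $\rho$. Interpret $R\Gamma$ over $B$ as the stalk at $f_0$ of the direct image. We used the following global properties of $A$, and each of them holds for $B$.
\begin{enumerate}
\item Lemma~\ref{lem:dim} and the local complete intersection property are inherited from $A'$, because $B\cap V_h'$ is open in $V_h'$ for every $h$.
\item The cohomology of $\ol X$, $Z$, and $\partial$ was identified with a stalk by (P3). Since $P$ has one branch, each of these spaces has a single point over $f_0$, so the identification still holds. For $Z$, we use that $d\phi_0$ vanishes to order $\rho-1$ at $t=0$.
\item In Proposition~\ref{prop:few}, we used that $Y(\sigma,n)\to J(\sigma,n)$ is a homotopy equivalence. For large $\rho$, this follows from Lemma~\ref{lem:interp}(2), applied to $\phi_0$ with all divisors supported at $t=0$. The inclusion $J_\Omega\subset J$ is a homotopy equivalence, by scaling $t$.
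\end{enumerate}
The other arguments in Sections~\ref{sec:zero} and~\ref{sec:boundary} are local or formal, and apply unchanged. We conclude that
\[
H^i(\M_g)=H^i(V_g')\to H^i(V_g(P))
\]
is an isomorphism for $i\leq k$.
\end{proof}

\begin{thebibliography}{BBD}
\bibitem[AC]{AC} E.~Arbarello and M.~Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES 88 (1998).
\bibitem[Au]{Au} A.~Aumonier, \emph{An h-principle for complements of discriminants}, arXiv:2112.00326.
\bibitem[Ay]{Ay} D.~Ayala, \emph{Homological stability among moduli spaces of holomorphic curves in complex projective space}, arXiv:0811.2274.
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bi]{Bi} A.~Bianchi, \emph{Moduli spaces of Riemann surfaces as Hurwitz spaces}, Adv. Math. 430 (2023).
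\bibitem[CMS]{CMS} P.~Cadman, D.~Mond, and D.~van Straten, \emph{Logarithmic vector fields and the Severi strata in the discriminant}, arXiv:1609.09305.
\bibitem[CEF]{CEF} T.~Church, J.~Ellenberg, and B.~Farb, \emph{FI-modules and stability for representations of symmetric groups}, Duke Math. J. 164 (2015).
\bibitem[DP]{DP} A.~Deopurkar and A.~Patel, \emph{The Picard rank conjecture for the Hurwitz spaces of degree up to five}, arXiv:1402.1439.
\bibitem[Di]{Di} S.~Diaz, \emph{A bound on the dimensions of complete subvarieties of $\mathcal M_g$}, Duke Math. J. 51 (1984).
\bibitem[DH1]{DH1} S.~Diaz and J.~Harris, \emph{Geometry of the Severi variety}, Trans. Amer. Math. Soc. 309 (1988).
\bibitem[DH2]{DH2} S.~Diaz and J.~Harris, \emph{Ideals associated to deformations of singular plane curves}, Trans. Amer. Math. Soc. 309 (1988).
\bibitem[Dim]{Dim} A.~Dimca, \emph{Sheaves in topology}, Springer, 2004.
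\bibitem[Ed]{Ed} D.~Edidin, \emph{Picard groups of Severi varieties}, Comm. Algebra 22 (1994).
\bibitem[GLS]{GLS} G.-M.~Greuel, C.~Lossen, and E.~Shustin, \emph{Introduction to singularities and deformations}, Springer, 2007.
\bibitem[GK]{GK} S.~Grushevsky and I.~Krichever, \emph{The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces}, arXiv:0810.2139.
\bibitem[Ha]{Ha} J.~Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986).
\bibitem[LL]{LL} A.~Landesman and I.~Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem[Lo]{Lo} E.~Looijenga, \emph{On the tautological ring of $\mathcal M_g$}, Invent. Math. 121 (1995).
\bibitem[MW]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).
\bibitem[Mu]{Mu} S.~Mullane, \emph{The Hurwitz space Picard rank conjecture for $d>g-1$}, Adv. Math. 430 (2023).
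\bibitem[Sh]{Sh} V.~Shende, \emph{Hilbert schemes of points on a locally planar curve and the Severi strata of its versal deformation}, arXiv:1009.0914.
\bibitem[Te]{Te} B.~Teissier, \emph{R\'esolution simultan\'ee I}, Lecture Notes in Math. 777, Springer, 1980.
\bibitem[To]{To} O.~Tommasi, \emph{Stable cohomology of spaces of non-singular hypersurfaces}, Adv. Math. 265 (2014).
\bibitem[Wa]{Wa} N.~Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of Moduli III, 2013.
\bibitem[We]{We} H.~Wen, \emph{The rational Picard group of simple Hurwitz spaces}, arXiv:2611.37988.
\end{thebibliography}

\end{document}
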